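\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Nodal sets determine the operator]{Nodal sets of eigenfunctions determine\\ the metric and the potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let
$$
H=-\Delta_g+q,\qquad \tilde H=-\Delta_{\tilde g}+\tilde q
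$$
be operators with smooth coefficients in dimension $n\geq2$, on a closed manifold or on an arbitrary domain with Dirichlet conditions. We prove that if their $k$th eigenfunctions have the same nodal set for every $k$, then $\tilde H=cH+b$ for two constants $c>0$ and $b$. This settles uniqueness in the inverse nodal problem, with no assumption on the geometry. The nodal sets inside an open set already determine the metric there, up to a constant factor. On a negatively curved surface, any infinite sequence of nodal sets with their indices determines the metric in the same sense. The main tool is a version of Murdoch's division lemma for solutions of the Helmholtz equation.
\end{abstract}

\maketitle

\section{Introduction}

Solutions of an elliptic equation that share a zero set are comparable to one another. For harmonic functions, Mangoubi \cite{Man14} proved a Harnack inequality for their ratio in the plane. Logunov and Malinnikova \cite{LogMal15,LogMal16} proved it in every dimension, together with analyticity of the ratio. For variable coefficients, Lin and Lin \cite{LinLin22} obtained H\"older continuity, Terracini, Tortone and Vita \cite{TerTorVit26} obtained gradient estimates in the plane, and Vita \cite{Vit26} recently established Schauder estimates of every order in every dimension. The proof in \cite{Vit26} is a blow-up argument ending in \emph{Murdoch's division lemma} \cite{Mur64}: a harmonic polynomial divides each polynomial that vanishes on its real zero set.

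These works measure how far a zero set determines a solution. Here we ask whether zero sets determine the equation. For eigenfunctions this is the \emph{inverse nodal problem}: to recover a vibrating body from the sets that stay at rest in its normal modes. In one dimension it was solved by McLaughlin \cite{McL88} and by Hald and McLaughlin \cite{HalMcL89}. In dimension two, Hald and McLaughlin \cite{HalMcL96} recovered a smooth potential on rectangles whose side ratio satisfies a Diophantine condition; see \cite{LeeMcL97} for the density of a membrane. That approach perturbs explicit eigenfunctions whose nodal domains are small. In general neither feature is available. Eigenfunctions of arbitrarily high energy may have just two nodal domains, and we know of no earlier uniqueness theorem for a general domain or a general unknown metric.

Let $M$ be a closed smooth manifold of dimension $n\geq2$ and let $\Omega\subseteq M$ be open and connected. We allow $\Omega=M$, and we ask for no regularity of $\partial\Omega$. Given smooth metrics $g,\tilde g$ and smooth real functions $q,\tilde q$ on $M$, consider
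\begin{equation*}
H=-\Delta_g+q,\qquad \tilde H=-\Delta_{\tilde g}+\tilde q\qquad\text{in }\Omega,
\end{equation*}
with Dirichlet conditions. Their principal symbols are $p(x,\xi)=|\xi|_g^2$ and $\tilde p(x,\xi)=|\xi|_{\tilde g}^2$. An \emph{eigenbasis} is an orthonormal basis of real eigenfunctions, listed by nondecreasing eigenvalue. Any choice inside a multiple eigenspace is allowed. We write $Z(u)=\{x\in\Omega:u(x)=0\}$.

Replacing $H$ by $cH+b$ does not change any nodal set. Our first result says that this is the only ambiguity.

\begin{Theorem}\label{thm:main}
Let $(u_k)$ and $(v_k)$ be eigenbases of $H$ and $\tilde H$, and let $O\subseteq\Omega$ be nonempty, open and connected. Assume that
$$
Z(u_k)\cap O=Z(v_k)\cap O
$$
for all $k$ in a set of density one. Then $g=c\tilde g$ in $O$, where $c=(\vol_g\Omega/\vol_{\tilde g}\Omega)^{2/n}$. If $O=\Omega$, then $\tilde H=cH+b$ for some $b\in\R$.
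\end{Theorem}

Bounded Euclidean domains are included, as subsets of a torus. The operator $-\operatorname{div}(A\nabla\cdot)$ is conjugate, by a positive function, to an operator $H$ with $g^{-1}=A$. Hence its Dirichlet nodal sets determine a smooth symmetric elliptic matrix $A$ up to a constant factor.

The order of the eigenfunctions matters, since product metrics $g_1+g_2$ and $g_1+tg_2$ have the same eigenfunctions in a different order. The second result shows that such examples always come from a conservation law.

\begin{Theorem}\label{thm:unordered}
Let $(u_k)$ be an eigenbasis of $H$, and let $(v_k)$ be linearly independent real eigenfunctions of $\tilde H$, in any order. If $Z(u_k)=Z(v_k)$ for every $k$, then the Poisson bracket $\{p,\tilde p\}$ vanishes on $T^*\Omega$. If moreover $\tilde p=cp$ for a constant $c$, then $\tilde H=cH+b$ for some $b\in\R$.
\end{Theorem}

The identity $\{p,\tilde p\}=0$ forces $\tilde p=cp$ when the two metrics are conformal, and when $\Omega=M$ and the geodesic flow of $g$ has a dense orbit in the unit cotangent bundle.

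A sparse family of nodal sets does not suffice in general. On a flat torus, $Z(\sin kx_1)$ is the nodal set of an eigenfunction of $-\Delta+\tilde q(x_2)$, whatever $\tilde q$ is. On negatively curved surfaces much less information is needed.

\begin{Theorem}\label{thm:anosov}
Let $\Omega=M$ be an oriented surface, let $q=\tilde q=0$, and assume that the geodesic flow of $g$ is Anosov.
\begin{itemize}
\item[$i)$] If $(u_k),(v_k)$ are eigenbases and $Z(u_k)=Z(v_k)$ for infinitely many $k$, then $\tilde g$ is a constant multiple of $g$.
\item[$ii)$] Assume that the flow of $\tilde g$ is Anosov too, and let $O$ be nonempty, open and connected. If $u_k,v_k$ are any real eigenfunctions of $H,\tilde H$ with $Z(u_k)\cap O=Z(v_k)\cap O$, and the eigenvalues of the $u_k$ tend to infinity, then $\tilde g$ is a constant multiple of $g$ in $O$.
\end{itemize}
\end{Theorem}

All three theorems rest on a rigidity property of entire solutions of two different equations.

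\begin{Theorem}\label{thm:waves}
Let $Q_1,Q_2$ be positive definite quadratic forms on $\R^n$ and let $c\geq0$. Let $U,V$ be nontrivial real solutions of
$$
Q_1(\partial)U+U=0,\qquad Q_2(\partial)V+cV=0\qquad\text{in }\R^n,
$$
with $UV\geq0$. If $U$ has polynomial growth, then for each $\xi\in\supp\hat U$ there is $a\in\R^n$ such that $Q_2(a+i\xi)+c=0$. In particular,
$$
Q_2(\xi)\geq c\qquad\forall\,\xi\in\supp\hat U.
$$
\end{Theorem}

No growth condition is imposed on $V$. The inequality can be strict, as $U=\sin x_1$ and $V=\sin x_1\cosh(x_2/2)$ show. Recovering a band-limited function from its real zeros is a classical theme in signal theory \cite{Log77,CurOpp87}. Here, however, $V$ need not be tempered and $U$ need not be periodic.

\subsection{Strategy of the argument}
An eigenvalue is the lowest Dirichlet eigenvalue of each nodal domain. Testing this property of $v_k$ against $u_k$ bounds an \emph{average} of $\tilde p$ over the frequencies of $u_k$ from below. Such averaged inequalities do not force two anisotropic metrics to be proportional. We need the bound at \emph{every} frequency, and for this we must use that both equations hold across the nodal set.

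Recall the argument behind Murdoch's lemma, which goes back to Brelot and Choquet \cite{BreCho55}. If a harmonic polynomial factors as $FG$ with $G\geq0$ nonconstant, then its top homogeneous part is orthogonal to that of $F$ on the sphere, although their product has a sign. We replace the degree by a convex set of frequencies, and orthogonality of spherical harmonics by disjointness of spectra. The main steps are the following.
\begin{itemize}
\item[$1)$] After suitable real translations and dilations, the normalized logarithm of a holomorphic function converges to $a\cdot x+\sigma_K(y)$, where $\sigma_K$ is the support function of a convex set $K$. Under multiplication these sets add.
\item[$2)$] For a solution, the extreme points of $K$ lie on an ellipsoid. A function with the same sign must have a frequency on that ellipsoid. By strict convexity, a nonnegative factor has $K=\{0\}$.
\item[$3)$] The functions $U$ and $V$ are nonnegative multiples of their greatest common divisor. So they have the same set $K$, which gives Theorem \ref{thm:waves}.
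\item[$4)$] A blow-up at the scale of one wavelength turns this into an inequality on the support of each semiclassical measure. An eigenbasis fills phase space, and the metric is determined.
\end{itemize}
The potential is invisible at the scale of one wavelength. We recover it by comparing the averaged inequality with a trace asymptotic.

\subsection{Structure of the paper}
Section \ref{sec:division} contains the division lemma, and Section \ref{sec:waves} proves Theorem \ref{thm:waves}. Section \ref{sec:metric} treats the metric, and Section \ref{sec:potential} treats the potential and completes the proofs. Appendix \ref{app} states the classical facts (A1)--(A7) used along the way.\\

{\bf Notation.} We write $z=x+iy\in\C^n$. The open balls centered at the origin are $B_r\subset\R^n$ and $\B_r\subset\C^n$. A holomorphic function is \emph{real} if $f(\bar z)=\overline{f(z)}$, and psh stands for plurisubharmonic. Quadratic forms are extended bilinearly to $\C^n$. We set $\sigma_K(y)=\max_{\xi\in K}y\cdot\xi$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The constants $C,\kappa>0$ may change from line to line. We pass to subsequences without relabeling.

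\section{A division lemma at exponential scale}\label{sec:division}

\subsection{Flat profiles}
A psh function $\phi\not\equiv-\infty$ is \emph{admissible} if its domain is connected, meets $\R^n$, is invariant under conjugation, and $\phi(\bar z)=\phi(z)$. Its \emph{rescalings} are the functions
$$
t^{-1}\big(\phi(x_0+tz)-\beta\big),\qquad x_0\in\R^n,\quad t>0,\quad\beta\in\R.
$$
A \emph{profile} of $\phi$ is a psh function on $\C^n$ which is the $L^1_\loc$ limit of rescalings whose domains exhaust $\C^n$. A profile of a profile is a profile, and so is a limit of profiles. A profile is \emph{flat} if it equals $a\cdot x+\sigma_K(y)$, with $a\in\R^n$ and $K=-K$ nonempty, compact and convex. We call $a$ its slope.

Let $\psi$ be admissible on $\C^n$ with $\psi\le C|y|$. The function $m(y)=\sup_x\psi(x+iy)$ is even, finite by (A2), and convex by the three lines theorem. Since $m(0)\le0$, the limit $\sigma_\psi(y)=\lim_{t\to\infty}m(ty)/t$ is the support function of a symmetric compact convex set, and
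\begin{equation}\label{eq:support}
\psi(z)\le\sigma_\psi(y).
\end{equation}

\begin{Lemma}\label{lem:flat}
Let $\psi$ be admissible on $\C^n$ with $\psi\le C|y|$, and let $\omega_1\in\R^n\setminus\{0\}$. Then $\psi$ has a profile $\sigma_K(y)$ with $\sigma_K\le\sigma_\psi$ and $\sigma_K(\omega_1)=\sigma_\psi(\omega_1)$.
\end{Lemma}

\begin{proof}
All rescalings in this proof have $\beta=0$, so they preserve \eqref{eq:support}. Write $\sigma=\sigma_\psi$.

{\bf Step 1: blow-down.} This step is known, see \cite{HorSig98}; we include the argument. By (A1), $\psi(t_kz)/t_k\to\Psi$ along some sequence $t_k\to\infty$. We claim that
\begin{equation}\label{eq:lines}
\Psi(\zeta\eta)=\sigma(\eta)\im\zeta\qquad\forall\,\eta\in\R^n,\quad\im\zeta\geq0.
\end{equation}
By the maximum principle and upper semicontinuity, it suffices to show that $\Psi(i\eta)=\sigma(\eta)$ for $\eta\neq0$. If this fails, (A1) gives $\delta>0$ such that $\psi(t_kz)/t_k\le\sigma(y)-\delta$ in a fixed neighborhood of $i\eta$, for large $k$. So there is $\varepsilon\in(0,1)$ with the following property. For each $x\in\R^n$, the function
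$$
s(\zeta)=\psi(x+\zeta\eta)-\sigma(\eta)\im\zeta,
$$
which is subharmonic and nonpositive in the upper half-plane, is at most $-\delta t_k$ on the disc $|\zeta-it_k|\le\varepsilon t_k$ when $k$ is large. Comparison with the Green function gives, outside that disc,
$$
s(\zeta)\le-\frac{\delta t_k}{\log(3/\varepsilon)}\log\left|\frac{\zeta+it_k}{\zeta-it_k}\right|\longrightarrow-\frac{2\delta\im\zeta}{\log(3/\varepsilon)}.
$$
The limit does not depend on $x$. This contradicts the definition of $\sigma(\eta)$.

{\bf Step 2: one direction.} Given $\omega\neq0$, let $\psi'$ be a limit of $\Psi(\omega+rz)/r$ as $r\to0$. It exists by (A1), because $\Psi(\omega)=0$. For $x\in\R^n$ and $t\geq0$, put $z_r=x+it(\omega+rx)$. Then $\omega+rz_r=(1+irt)(\omega+rx)$, so \eqref{eq:lines} gives $\Psi(\omega+rz_r)/r=t\sigma(\omega+rx)$. By (A1) and \eqref{eq:support},
\begin{equation}\label{eq:direction}
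\psi'(x+it\omega)=t\sigma(\omega)\qquad\forall\,x\in\R^n,\quad t\geq0.
\end{equation}
For the same reasons, \eqref{eq:direction} passes to all limits of rescalings of $\psi'$.

{\bf Step 3: all directions.} Let $\omega_1,\omega_2,\dots$ be dense in $\R^n\setminus\{0\}$. Put $\psi_0=\psi$, and obtain $\psi_k$ by applying Steps 1 and 2 to $\psi_{k-1}$ and $\omega_k$. The functions $\sigma_{\psi_k}$ decrease to a support function $\sigma_K$. For $l\geq k$ we have
$$
\psi_l(x+it\omega_k)=t\sigma_{\psi_{k-1}}(\omega_k),
$$
and therefore $\sigma_K(\omega_k)=\sigma_{\psi_{k-1}}(\omega_k)$. A limit $\psi_\infty$ of the $\psi_l$ satisfies $\psi_\infty\le\sigma_K(y)$, with equality when $y=\omega_k$. Upper semicontinuity gives equality everywhere.
\end{proof}

\begin{Lemma}\label{lem:touch}
Every admissible $\phi$ has a flat profile. If $x_0$ is real, $\phi(x_0)>-\infty$, and
\begin{equation}\label{eq:touch}
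\phi(x_0+x)\le\phi(x_0)+a\cdot x+A|x|^2\qquad\text{for small real }x,
\end{equation}
then $\phi$ has a flat profile with slope $a$.
\end{Lemma}

\begin{proof}
By (A2), $\phi(x_1)>-\infty$ at some real point. If $A$ is large, the maximum of $\phi(x)-A|x-x_1|^2$ on a small closed real ball around $x_1$ is interior. So \eqref{eq:touch} holds for some $x_0$ and $a$.

Assume \eqref{eq:touch}. By (A2),
$$
\phi(x_0+z)-\phi(x_0)-\re(a\cdot z+Az\cdot z)\le C|y|
$$
near the origin, where the left side vanishes. By (A1), the rescalings $(\phi(x_0+tz)-\phi(x_0))/t$ converge along a sequence $t\to0$ to $a\cdot x+\psi$, where $\psi$ is admissible and $\psi\le C|y|$. Apply Lemma \ref{lem:flat} to $\psi$.
\end{proof}

\subsection{Frequencies of solutions}
Let $N_j\to\infty$, and let $f_j$ be real holomorphic functions on domains exhausting $\C^n$. We write $f_j\sim(a,K)$ if
$$
N_j^{-1}\log|f_j|\longrightarrow a\cdot x+\sigma_K(y)\qquad\text{in }L^1_\loc(\C^n).
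$$
In this case (A1) gives, locally uniformly,
\begin{equation}\label{eq:upper}
|f_j(z)|\le\exp\big(N_j(a\cdot x+\sigma_K(y)+o(1))\big).
\end{equation}
We shall consider solutions of
\begin{equation}\label{eq:pde}
Q(N_j^{-1}\partial)f_j+\theta_jf_j=0,\qquad\theta_j\to\theta\geq0,
\end{equation}
with $Q$ positive definite. For $a\in\R^n$, set
$$
\Sigma_a=\{\xi\in\R^n:\ Q(a+i\xi)+\theta=0\}.
$$
This is a nonempty compact subset of the ellipsoid $\{Q(\xi)=Q(a)+\theta\}$.

\begin{remark}\label{rem:transfer}
Suppose that $N_j^{-1}\log|f_j|\to\phi$ on some domain, and that $\phi$ has the flat profile $a\cdot x+\sigma_K(y)$. A diagonal argument gives a subsequence, real points $x_j$, and numbers $t_j,\gamma_j>0$ such that $t_jN_j\to\infty$ and
$$
\gamma_jf_j(x_j+t_jz)\sim(a,K)\qquad\text{with respect to }t_jN_j.
$$
This change of variables preserves \eqref{eq:pde}, as well as relations of sign and divisibility. Flat functions are invariant under rescaling, up to constants. Hence we may also require that finitely many given relations $F_j\sim(b,L)$ persist, after multiplying by positive constants. We call this operation \emph{flattening} $f_j$.
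\end{remark}

\begin{Lemma}\label{lem:spectrum}
Let $f_j\sim(a,K)$ satisfy \eqref{eq:pde}. Then:
\begin{itemize}
\item[$i)$] $K=\conv(K\cap\Sigma_a)$;
\item[$ii)$] if $F_j\sim(b,L)$ and $f_jF_j\geq0$ at real points, then $L\cap\Sigma_a\neq\emptyset$.
\end{itemize}
\end{Lemma}

\begin{proof}
We often omit the index $j$. Replace $f$ by $e^{-Na\cdot z}f$ and $F$ by $e^{-Nb\cdot z}F$. Then $f\sim(0,K)$, $F\sim(0,L)$, and $Q(a+N^{-1}\partial)f+\theta_jf=0$.

We use the cutoffs of analytic microlocal analysis \cite[Sections 1.4 and 8.4]{Hor90}. Let $\ell=\lfloor\delta N\rfloor$, with $\delta\in(0,1)$ to be chosen. Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ in $B_1$, whose derivatives of order $k\le2\ell$ along unit vectors are bounded by $(C_0\ell)^k$, where $C_0=C_0(n)\geq1$. Set
$$
Tf(\xi)=\int\chi(x)f(x)e^{-iNx\cdot\xi}\,dx.
$$
By \eqref{eq:upper}, $|Tf|$ and $|TF|$ are at most $e^{o(N)}$. We claim that for every $\varepsilon>0$ and every sufficiently small $\delta$ there is $\kappa>0$ such that, for large $j$,
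\begin{align}
|Tf(\xi)|&\le e^{-\kappa N}&&\text{if }\dist(\xi,K)\geq\varepsilon,\label{eq:offK}\\
|Tf(\xi)|&\le e^{-\kappa N}\langle\xi\rangle^{-n-1}&&\text{if }\dist(\xi,\Sigma_a)\geq\varepsilon.\label{eq:offS}
\end{align}

{\bf Step 1: proof of \eqref{eq:offK}.} Choose a unit vector $\omega$ with $\sigma_K(\omega)+\omega\cdot\xi\le-\varepsilon$. The function $G(z)=f(z)e^{-iNz\cdot\xi}$ satisfies $|G(x+it\omega)|\le e^{N(-\varepsilon t+o(1))}$ for $x\in B_2$ and $0\le t\le1$. Put
$$
I(t)=\int\sum_{k=0}^{\ell}\frac{(it\partial_\omega)^k\chi(x)}{k!}\,G(x+it\omega)\,dx,
$$
so that $I(0)=Tf(\xi)$. Integration by parts gives
$$
I'(t)=-\int\frac{t^\ell(i\partial_\omega)^{\ell+1}\chi(x)}{\ell!}\,G(x+it\omega)\,dx.
$$
Let $t_0=(e^2C_0)^{-1}$. Then $|I'|\le e^{-\ell+o(N)}$ on $[0,t_0]$, and $|I(t_0)|\le e^{C_0\ell t_0-\varepsilon t_0N+o(N)}$. This proves \eqref{eq:offK} when $\delta\le\varepsilon/(2C_0)$. The equation was not used, so the same bound holds for $F$ and $L$.

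{\bf Step 2: proof of \eqref{eq:offS}.} Here $|Q(a+i\xi)+\theta_j|\geq\kappa_\varepsilon\langle\xi\rangle^2$ for large $j$. By the equation, the integral defining $Tf(\xi)$ is unchanged when $\chi$ is replaced by $\mathcal R^\ell\chi$, where
$$
\mathcal R=\frac{Q(a+i\xi)-Q(a+i\xi-N^{-1}\partial)}{Q(a+i\xi)+\theta_j}.
$$
This operator has constant coefficients, order two, and no term of order zero. Therefore $|\mathcal R^\ell\chi|\le(C_\varepsilon\delta/\langle\xi\rangle)^\ell$, and \eqref{eq:offS} follows when $C_\varepsilon\delta\le1/2$.

{\bf Step 3: proof of $i)$.} Let $E_\varepsilon$ be the set of points at distance less than $\varepsilon$ from both $K$ and $\Sigma_a$. By \eqref{eq:offK} and \eqref{eq:offS}, the integral of $|Tf|$ outside $E_\varepsilon$ is exponentially small. By Fourier inversion, the entire function
$$
f^*(z)=\Big(\frac N{2\pi}\Big)^n\int_{E_\varepsilon}e^{iNz\cdot\xi}\,Tf(\xi)\,d\xi
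$$
satisfies $|f-f^*|\le e^{-\kappa N}$ in $B_1$. Also $|f-f^*|\le e^{CN}$ in $\B_1$. By (A2), $|f-f^*|\le e^{-\kappa N/2}$ in a fixed complex neighborhood of the origin. Letting $j\to\infty$ there, we obtain
$$
0\le\sigma_K(y)\le\max\Big\{\sup_{\xi\in E_\varepsilon}(-y\cdot\xi),\,-\kappa/2\Big\}.
$$
Hence $\sigma_K(y)\le\sup_{E_\varepsilon}(-y\cdot\xi)$ for small $y$, and so for all $y$. Let $\varepsilon\to0$ and recall that $K=-K$.

{\bf Step 4: proof of $ii)$.} Suppose that $\dist(L,\Sigma_a)=2\varepsilon>0$. We use \eqref{eq:offS} away from $\Sigma_a$, and \eqref{eq:offK} for $F$ near $\Sigma_a$. Since $fF\geq0$, Parseval's identity gives
$$
\int_{B_1}|fF|\le\int\chi^2fF=\Big(\frac N{2\pi}\Big)^n\int Tf\,\overline{TF}\,d\xi\le e^{-\kappa N}.
$$
Cauchy estimates on polydiscs of radius $1/N$ and \eqref{eq:upper} give $|\nabla(fF)|\le e^{o(N)}$ in $B_1$. So $|fF|$ is exponentially small in $B_{1/2}$, and by (A2) also in a complex neighborhood of the origin. This is impossible, because $N^{-1}\log|fF|\to\sigma_K(y)+\sigma_L(y)\geq0$.
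\end{proof}

\subsection{Nonnegative factors}
The next statement takes the place of Murdoch's lemma.

\begin{Lemma}\label{lem:division}
Let $f_j\sim(a,K)$ satisfy \eqref{eq:pde}, and let $F_j\sim(b,L)$. If $f_j/F_j$ is holomorphic, and nonnegative at real points, then $K=L$.
\end{Lemma}

\begin{proof}
The function $(a-b)\cdot x+\sigma_K(y)-\sigma_L(y)$ is the limit of $N_j^{-1}\log|f_j/F_j|$, so it is psh. Thus $\sigma_K-\sigma_L$ is convex, even and homogeneous. It follows that $K=L+J$ for a compact convex set $J=-J$.

By Lemma \ref{lem:spectrum}, $Q\le Q(a)+\theta$ on $K$, and there is $\xi\in L$ with $Q(\xi)=Q(a)+\theta$. For $\eta\in J$ we have $\xi\pm\eta\in K$, and hence
$$
2Q(\xi)+2Q(\eta)=Q(\xi+\eta)+Q(\xi-\eta)\le2Q(\xi).
$$
Therefore $J=\{0\}$.
\end{proof}

\section{Entire solutions with the same sign}\label{sec:waves}

\begin{proof}[Proof of Theorem \ref{thm:waves}]
After a linear change of variables, $Q_1(\xi)=|\xi|^2$. Then $\supp\hat U$ is a symmetric subset of the unit sphere. Fix $\xi_0\in\supp\hat U$. By (A4), $U$ and $V$ are real entire functions.

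{\bf Step 1: flattening $U$ while keeping $\xi_0$.} By the Paley--Wiener--Schwartz theorem, for some $m$,
\begin{equation}\label{eq:PW}
|U(z)|\le C(1+|z|)^me^{|y|}.
\end{equation}
Set $\mathcal M(t)=\sup_x(1+|x|)^{-m-1}|U(x+it\xi_0)|$. We claim that $\limsup_{t\to\infty}t^{-1}\log\mathcal M(t)\geq1$. Otherwise, for some $\varepsilon>0$, the distributions $e^{-t(1-\varepsilon+\xi_0\cdot\xi)}\hat U$, $t\geq0$, are bounded in $\mathcal S'$. If $\varphi$ is a test function supported in $\{1-\varepsilon+\xi_0\cdot\xi<0\}$, then $e^{t(1-\varepsilon+\xi_0\cdot\xi)}\varphi\to0$ in $\mathcal S$, and so $\langle\hat U,\varphi\rangle=0$. This contradicts $-\xi_0\in\supp\hat U$.

Thus there are $N_j\to\infty$ and $x_j\in\R^n$ with
$$
|U(x_j+iN_j\xi_0)|\geq(1+|x_j|)^{m+1}e^{(1-o(1))N_j}.
$$
By \eqref{eq:PW}, $\log(1+|x_j|)=o(N_j)$. Put $U_j(z)=U(x_j+N_jz)$ and $V_j(z)=V(x_j+N_jz)$. They solve \eqref{eq:pde} with $(Q,\theta_j)=(Q_1,1)$ and $(Q_2,c)$, respectively. By \eqref{eq:PW} and (A1), $N_j^{-1}\log|U_j|$ converges to an admissible $\psi$ with $\psi\le|y|$ and $\psi(i\xi_0)=1$. In particular $\sigma_\psi(\xi_0)=1$.

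We apply Lemma \ref{lem:flat} with $\omega_1=\xi_0$ and flatten $U_j$. Here and below, each change of variables is made in all functions at once. We obtain
\begin{equation}\label{eq:Uflat}
U_j\sim(0,K),\qquad \xi_0\in K\subseteq\overline{B_1}.
\end{equation}

{\bf Step 2: growth of $V_j$.} We claim that
$$
A_j=\frac12\log\frac{\max_{\overline{B_1}}|V_j|}{\max_{\overline{B_{1/2}}}|V_j|}=O(N_j).
$$
This is in the spirit of the nodal lower bounds of \cite{LogPriSar23,Wan26}, but we prove it directly. Suppose that $A_j/N_j\to\infty$. Let $x_j$ now denote a maximum point in $B_2$ of
$$
\log|V_j(x)|-\frac{A_j}{2-|x|}.
$$
The maximum exceeds $\log\max_{\overline{B_{1/2}}}|V_j|$, so $|x_j|>1/2$. Set
$$
d_j=2-|x_j|,\qquad N_j'=\frac{A_j}{d_j},\qquad f_j(z)=\frac{V_j(x_j+d_jz/4)}{|V_j(x_j)|},\qquad F_j(z)=U_j(x_j+d_jz/4).
$$
With respect to $N'_j$, the functions $f_j$ solve \eqref{eq:pde} with $Q=Q_2$ and $\theta=0$. By maximality, for $x\in B_1$,
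$$
\frac{\log|f_j(x)|}{N_j'}\le\frac{d_j}{2-|x_j+d_jx/4|}-1\le a_j\cdot x+C|x|^2,\qquad a_j=\frac{x_j}{4|x_j|}.
$$
Let $a_j\to a\neq0$. By (A4) and (A2), in a fixed complex neighborhood of the origin,
$$
\frac{\log|f_j(z)|}{N_j'}\le\re(a_j\cdot z+Cz\cdot z)+C|y|.
$$
Since $|f_j(0)|=1$, the left side converges to an admissible function which satisfies \eqref{eq:touch} at $x_0=0$ with slope $a$.

Next, \eqref{eq:upper} gives $\log|F_j|\le CN_j=o(N_j')$ on compact sets. The function $\max_{|z-x_j|\le r}\log|U_j(z)|$ is convex in $\log r$. By \eqref{eq:Uflat}, it is at least $-o(N_j)$ at $r=3$ and at most $CN_j$ at $r=6$. Consequently
$$
\frac1{N_j'}\max_{\overline{\B_1}}\log|F_j|\geq-C\,\frac{N_j}{A_j}\,d_j\log\frac{12}{d_j}\longrightarrow0.
$$
By (A1) and the maximum principle, $F_j\sim(0,\{0\})$ with respect to $N_j'$.

Now flatten $f_j$ with slope $a$, using Lemma \ref{lem:touch}. Since $f_jF_j\geq0$, Lemma \ref{lem:spectrum} point $ii)$ gives $0\in\Sigma_a$. This means $Q_2(a)=0$, a contradiction.

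{\bf Step 3: flattening $V_j$.} Normalize $\max_{\overline{B_{1/2}}}|V_j|=1$. By Step 2 and (A4), $N_j^{-1}\log|V_j|$ is bounded above in a fixed complex neighborhood of $\overline{B_{1/2}}$. By (A1) it converges there to an admissible function. Using Lemma \ref{lem:touch}, we flatten $V_j$ and keep \eqref{eq:Uflat}. Thus
\begin{equation}\label{eq:Vflat}
V_j\sim(a,K')
\end{equation}
for some $a$ and $K'$. The functions $U_j,V_j$ are still entire, and $U_jV_j\geq0$ on $\R^n$.

{\bf Step 4: the common factor.} The second Cousin problem is solvable in $\C^n$. So there is an entire function $F_j$ whose divisor is the common part of the divisors of $U_j$ and $V_j$. This divisor is invariant under conjugation. Hence $\overline{F_j(\bar z)}=e^{w}F_j(z)$ for an entire $w$ with $w(z)+\overline{w(\bar z)}=0$. Multiplying by $e^{w/2}$, we may assume that $F_j$ is real.

The entire functions $G=U_j/F_j$ and $\tilde G=V_j/F_j$ are real, and $G\tilde G\geq0$ on $\R^n$. Their common zero set has complex codimension at least two. Its intersection $X$ with $\R^n$ therefore has dimension at most $n-2$, and $\R^n\setminus X$ is connected. On $\R^n\setminus X$ the function $G+\tilde G$ does not vanish, so it has one sign. Changing the sign of $F_j$ if needed, we get $G,\tilde G\geq0$ on $\R^n$.

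As measures, $0\le\Delta\log|F_j|\le\Delta\log|U_j|$, and by \eqref{eq:Uflat} the right side has mass $O(N_j)$ in $\B_2$. By (A3), we can multiply $F_j$ by the exponential of a real holomorphic function so that $N_j^{-1}\log|F_j|$ is bounded in $L^1(\B_1)$. This does not affect the signs of $G$ and $\tilde G$. By (A1) and Lemma \ref{lem:touch}, we can flatten $F_j$ and keep \eqref{eq:Uflat} and \eqref{eq:Vflat}. Thus $F_j\sim(b,L)$ for some $b$ and $L$.

{\bf Step 5: conclusion.} Lemma \ref{lem:division}, applied to $U_j$ and to $V_j$, gives $K=L=K'$. By \eqref{eq:Uflat}, the unit vector $\xi_0$ is an extreme point of this set. By Lemma \ref{lem:spectrum} point $i)$, applied to $V_j$, we have $Q_2(a+i\xi_0)+c=0$. Taking real parts gives $Q_2(\xi_0)=Q_2(a)+c\geq c$.
\end{proof}

\section{Determination of the metric}\label{sec:metric}

\subsection{Compactness}
Where one eigenfunction has a nontrivial blow-up, the other may be extremely small. We must show that it still has a nontrivial blow-up after its own normalization. This is a form of the frequency comparison of Lin and Lin \cite{LinLin22}; here is a short proof of what we need.

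\begin{Lemma}\label{lem:compact}
Let $U_k,V_k$ be nontrivial real solutions, in balls exhausting $\R^n$, of second order equations whose coefficients converge in $C^\infty_\loc$ to those of $Q_1(\partial)+1$ and $Q_2(\partial)+c$, respectively. Assume that $U_kV_k\geq0$ and that $U_k\to U\not\equiv0$ locally uniformly. Then a subsequence of $V_k/\max_{\overline{B_1}}|V_k|$ converges locally uniformly to a nontrivial solution of $Q_2(\partial)V+cV=0$.
\end{Lemma}

\begin{proof}
Normalize $\max_{\overline{B_1}}|V_k|=1$. By elliptic estimates, it suffices to bound $A_k=\frac12\log\max_{\overline{B_R}}|V_k|$ for each $R>1$. Suppose that $A_k\to\infty$. Let $x_k$ maximize $\log|V_k|-\Phi_k$ in $B_{2R}$, where
$$
\Phi_k(x)=\frac{A_kR}{2R-|x|}.
$$
The maximum is positive, so $|x_k|>1$. Put $s_k=(2R-|x_k|)^2/(A_kR)$. Then $s_k/(2R-|x_k|)\to0$, and
$$
\Phi_k(x_k+s_kx)-\Phi_k(x_k)\to a\cdot x
$$
locally uniformly, for a unit vector $a$. Hence $V_k(x_k+s_kx)/|V_k(x_k)|$ converges to a function $V_0$ with
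$$
Q_2(\partial)V_0=0,\qquad|V_0(x)|\le e^{a\cdot x},\qquad|V_0(0)|=1.
$$
By the doubling inequality in (A5), the functions $U_k(x_k+s_kx)$, normalized in $L^2(B_1)$, converge to a nontrivial solution $P$ of $Q_1(\partial)P=0$ with polynomial growth. So $P$ is a polynomial, and $PV_0\geq0$.

The function $G=e^{-a\cdot x}V_0$ is bounded, and $Q_2(a+i\xi)\hat G=0$. Since $Q_2(a)\ne0$, the Fourier transform of $PG$ vanishes near the origin. Therefore $\int PG|\varphi|^2=0$ whenever $\hat\varphi$ is a test function supported close to the origin. But $PG\geq0$, and all factors are analytic and nontrivial. This is a contradiction.
\end{proof}

\subsection{An inequality in phase space}
Semiclassical measures and the quantization $\Op_h$ are recalled in (A7).

\begin{Proposition}\label{prop:micro}
Let $O\subseteq\Omega$ be open and connected. Let $u_k,v_k$ be normalized real eigenfunctions of $H,\tilde H$, with eigenvalues $\lambda_k,\mu_k$, such that $Z(u_k)\cap O=Z(v_k)\cap O$. Assume that
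$$
h_k\to0,\qquad h_k^2\lambda_k\to E\in(0,\infty),\qquad h_k^2\mu_k\to c\in[0,\infty],
$$
and that $u_k$ has the semiclassical measure $\nu$ at scale $h_k$. Then
$$
\tilde p\geq c\qquad\text{on }\supp\nu\cap T^*O.
$$
\end{Proposition}

\begin{proof}
By (A5) we may assume that $u_kv_k\geq0$ in $O$. Suppose that $\tilde p(x_0,\xi_0)<c$ at a point of $\supp\nu\cap T^*O$. Take coordinates centered at $x_0$. Choose $r>0$ with $\overline{B_{3r}}\subset O$, and $f$ with $\hat f\in C_c^\infty(\R^n)$ and $\hat f(\xi_0)\neq0$, such that
\begin{equation}\label{eq:slow}
\tilde p<c\qquad\text{on }\overline{B_r}\times\supp\hat f.
\end{equation}
Let $\zeta\in C_c^\infty(B_{3r})$ equal $1$ in $B_{2r}$. For $x\in B_r$, define
$$
\alpha_k(x)=\int(\zeta u_k)(x+h_kX)f(-X)\,dX,\qquad\beta_k(x)=\int(\zeta u_k)^2(x+h_kX)\langle X\rangle^{-n-1}dX.
$$
We have $\alpha_k=\hat f(h_kD)(\zeta u_k)$, where $D=-i\partial$. Since $(x_0,\xi_0)\in\supp\nu$, it follows that $\liminf\int_{B_r}|\alpha_k|^2>0$. By Fubini's theorem, $\int_{B_r}\beta_k\le C$. So there are points $x_k\in B_r$ with
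$$
\alpha_k(x_k)\neq0,\qquad\beta_k(x_k)\le C|\alpha_k(x_k)|^2.
$$
Let $x_k\to x_*$, and set
$$
U_k(X)=\frac{(\zeta u_k)(x_k+h_kX)}{|\alpha_k(x_k)|},\qquad V_k(X)=v_k(x_k+h_kX).
$$
The $U_k$ are bounded in $L^2(\langle X\rangle^{-n-1}dX)$. They converge weakly in that space, and locally smoothly, to a solution of $p(x_*,\partial)U+EU=0$. By local elliptic estimates, $U$ has polynomial growth. Weak convergence gives $|(U*f)(0)|=1$. Hence there is
$$
\xi\in\supp\hat U\cap\supp\hat f.
$$

If $c=\infty$, then by (A5) the zeros of $V_k$, which are those of $U_k$, become dense in every ball. This forces $U\equiv0$, which is false. If $c<\infty$, Lemma \ref{lem:compact} gives a nontrivial solution of $\tilde p(x_*,\partial)V+cV=0$ with $UV\geq0$. Theorem \ref{thm:waves} yields $\tilde p(x_*,\xi)\geq c$, contrary to \eqref{eq:slow}.
\end{proof}

The next lemma expresses that an eigenbasis fills phase space.

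\begin{Lemma}\label{lem:fill}
Let $(u_k)$ be an eigenbasis of $H$ with eigenvalues $\lambda_k$, let $a\in C_c^\infty(T^*\Omega)$, and let $I_h\subseteq\mathbb N$ for $h>0$. Assume that
\begin{equation}\label{eq:fill}
\limsup_{h\to0}h^n\sum_{k\in I_h}\|\Op_h(a)u_k\|^2>0.
\end{equation}
Then there are $h_j\to0$ and $k_j\in I_{h_j}$ such that $h_j^2\lambda_{k_j}\to E\in(0,\infty)$ and $u_{k_j}$ has a semiclassical measure $\nu$ with $\int|a|^2d\nu>0$. Condition \eqref{eq:fill} holds if $a\not\equiv0$ and $I_h$ is a fixed set of density one.
\end{Lemma}

\begin{proof}
Write $A_h=\Op_h(a)$. Computing Hilbert--Schmidt norms by (A7), we get
\begin{equation}\label{eq:HS}
(2\pi h)^n\sum_k\|A_hu_k\|^2\to\int|a|^2,\qquad\sum_k(h^2\lambda_k)^2\|A_hu_k\|^2=\|A_hh^2H\|_{HS}^2\le Ch^{-n}.
\end{equation}
By the second bound and Weyl's law, the indices with $h^2\lambda_k\notin[1/T,T]$ contribute at most $C(T^{-2}+T^{-n/2})$ to the upper limit in \eqref{eq:fill}. For fixed large $T$ there remain $O(h^{-n})$ indices. Along a sequence $h_j\to0$, one of them lies in $I_{h_j}$ and has $\|A_{h_j}u_k\|\geq\kappa$. This proves the first claim. A set of density zero contains $o(h^{-n})$ of the remaining indices, and the second claim follows from \eqref{eq:HS}.
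\end{proof}

\subsection{Proofs of the statements on the metric}\label{sec:metric-proofs}
Below, $\lambda_k$ and $\mu_k$ are the eigenvalues of $u_k$ and $v_k$.

\begin{proof}[Proof of Theorem \ref{thm:main}, first part]
By Weyl's law, $\mu_k/\lambda_k\to c$. Suppose that $\tilde p<cp$ somewhere in $T^*O$, and take $a\not\equiv0$ supported where this holds. Lemma \ref{lem:fill} gives a sequence of indices at which the nodal sets agree in $O$, and whose measure $\nu$ charges $\supp a$. On $\supp\nu$ we have $p=E$, while $h_j^2\mu_{k_j}\to cE$. So Proposition \ref{prop:micro} gives $\tilde p\geq cp$ on $\supp\nu\cap T^*O$, a contradiction. Hence $\tilde p\geq cp$ in $T^*O$. Exchanging the two operators gives the opposite inequality. Thus $g=c\tilde g$ in $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unordered}, first part]
Let $J_h=\{k:h^2\mu_k\le1\}$. The $v_k$ are independent, so Weyl's law for $\tilde H$ gives
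$$
\limsup_{h\to0}(2\pi h)^n\#J_h\le\vol\{\tilde p\le1\},
$$
where $\vol$ is the Liouville measure on $T^*\Omega$. Along a sequence $h\to0$, there is therefore a positive measure $m$ on $T^*\Omega$, of mass at most $\vol\{\tilde p\le1\}$, such that
$$
(2\pi h)^n\sum_{k\in J_h}\langle\Op_h(a)u_k,u_k\rangle\to\int a\,dm\qquad\forall\,a\in C_c^\infty(T^*\Omega).
$$
Since $\langle[H,\Op_h(a)]u_k,u_k\rangle=0$, we have $\int\{p,a\}\,dm=0$ for every such $a$.

Let $a$ be supported in $\{\tilde p<1\}$. Then \eqref{eq:fill} fails for $I_h=\mathbb N\setminus J_h$. Indeed, Lemma \ref{lem:fill} would otherwise give a sequence that contradicts Proposition \ref{prop:micro} with $c\geq1$. By \eqref{eq:HS}, it follows that $\int|a|^2dm=\int|a|^2$. So $m$ equals Liouville measure on $\{\tilde p<1\}$, and by the bound on its mass it vanishes elsewhere.

The invariance of $m$ and the divergence theorem now give $\{p,\tilde p\}=0$ on $\{\tilde p=1\}$. By homogeneity this holds everywhere.
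\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:anosov}]
We use the theorem of Dyatlov, Jin and Nonnenmacher \cite{DyaJinNon22}: on a closed connected oriented surface with Anosov geodesic flow, every semiclassical measure of a sequence of Laplace eigenfunctions has the whole unit cotangent bundle as its support. Take $h_k=\lambda_k^{-1/2}$ and pass to a subsequence with $\mu_k/\lambda_k\to c\in[0,\infty]$. By Proposition \ref{prop:micro}, $c$ is finite and $\tilde p\geq cp$ in $T^*O$. In point $i)$ we take $O=M$.

In point $i)$, Weyl's law gives $c=\vol_gM/\vol_{\tilde g}M$. So the sets $\{\tilde p\le c\}\subseteq\{p\le1\}$ have the same volume, and $\tilde p=cp$.

In point $ii)$, the sets $Z(v_k)$ become dense in $O$ by (A5). Hence $\mu_k\to\infty$, since otherwise a subsequence of the normalized $v_k$ would converge to an eigenfunction vanishing in $O$. Exchanging the two operators, we find that $c>0$ and $p\geq\tilde p/c$ in $T^*O$.
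\end{proof}

\section{Determination of the potential}\label{sec:potential}
Once the metrics agree, inclusion of the nodal sets is enough.

\begin{Proposition}\label{prop:potential}
Let $\tilde H=H+W$, with $W\in C^\infty(M)$. Let $(u_k)$ be an eigenbasis of $H$, with eigenvalues $\lambda_k$. Let $(v_k)$ be linearly independent real eigenfunctions of $\tilde H$, with eigenvalues $\mu_k$. Assume that $Z(v_k)\subseteq Z(u_k)$ for $k$ in a set $J$ of density one, and that $\mu_k\le\lambda_k+C$ for $k\notin J$. Then $W$ is constant in $\Omega$.
\end{Proposition}

\begin{proof}
Integrals are over $\Omega$, with respect to the volume of $g$. Set
$$
w_k=\int Wu_k^2,\qquad s_k=\int(W-w_k)^2u_k^2,\qquad\overline W=\frac1{\vol_g\Omega}\int W.
$$

{\bf Step 1: an upper bound for each eigenvalue.} Let $k\in J$. For $\varphi\in C_c^\infty(\Omega\setminus Z(v_k))$, integration by parts gives
$$
\int|\nabla\varphi|^2+(q+W-\mu_k)\varphi^2=\int v_k^2\,|\nabla(\varphi/v_k)|^2\geq0.
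$$
The left side is therefore nonnegative on $H^1_0(\Omega\setminus Z(v_k))$. This space contains $fu_k$ for every $f\in C^\infty(M)$, because $u_k\in H^1_0(\Omega)$ is continuous in $\Omega$ and vanishes on $Z(v_k)$. Using the equation for $u_k$, we obtain
$$
(\mu_k-\lambda_k)\int f^2u_k^2\le\int\big(|\nabla f|^2+Wf^2\big)u_k^2.
$$
The choice $f=1-\varepsilon(W-w_k)$ gives
$$
(\mu_k-\lambda_k-w_k)(1+\varepsilon^2s_k)\le-2\varepsilon s_k+C_1\varepsilon^2,
$$
where $C_1>0$ depends only on $\|W\|_{C^1}$. The $s_k$ are bounded. Taking $\varepsilon=s_k/C_1$, we find
\begin{equation}\label{eq:gain}
\mu_k\le\lambda_k+w_k-\kappa s_k^2\qquad\forall\,k\in J.
\end{equation}

{\bf Step 2: a lower bound for the sum.} Let $(\tilde u_k)$ be an eigenbasis of $\tilde H$, with eigenvalues $\tilde\lambda_k$. We use the independence of the $v_k$, then the variational principle for sums of eigenvalues of $H$, and then (A6):
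$$
\sum_{k\le m}\mu_k\geq\sum_{k\le m}\tilde\lambda_k\geq\sum_{k\le m}\lambda_k+\sum_{k\le m}\int W\tilde u_k^2=\sum_{k\le m}\lambda_k+m\overline W+o(m).
$$
By (A6) we also have $\sum_{k\le m}w_k=m\overline W+o(m)$. Comparing with \eqref{eq:gain}, we get $\sum_{k\le m}s_k^2=o(m)$. Hence $s_k\to0$ along a set $J'$ of density one.

{\bf Step 3: conclusion.} Suppose that $W$ is not constant in $\Omega$. Take $a\not\equiv0$ supported where $\{p,W\}\neq0$. Lemma \ref{lem:fill} gives a sequence in $J'$ whose measure $\nu$ satisfies $\int|a|^2d\nu>0$. Along it we may assume that $w_k\to w_*$. Since $s_k\to0$, the measure $\nu$ is supported in $\{W=w_*\}$. Apply the invariance of $\nu$ to the symbol $(W-w_*)|a|^2\{p,W\}$. We obtain
$$
\int|a|^2\{p,W\}^2\,d\nu=0,
$$
a contradiction.
\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm:main} and \ref{thm:unordered}]
In both remaining statements we have $\tilde p=cp$ on $T^*\Omega$. So $c^{-1}\tilde H=H+W$, with $W=c^{-1}\tilde q-q$. We apply Proposition \ref{prop:potential} to this operator. In Theorem \ref{thm:unordered} we take $J=\mathbb N$. In Theorem \ref{thm:main} both sequences are ordered, so the min-max principle gives the required bound for $k\notin J$. In both cases $W$ is constant, and $\tilde H=cH+b$.
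\end{proof}

\appendix
\section{Classical facts}\label{app}

\smallskip\noindent\textit{(A1) Compactness and Hartogs' lemma} \cite[Section 4.1]{Hor90}.
Let $\phi_j$ be psh and locally uniformly bounded above on a connected open set. The upper bound is automatic if the sequence is bounded in $L^1_\loc$. Then either $\phi_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_\loc$ to a psh function $\phi$. In the second case, along that subsequence,
$$
\limsup_j\sup_X(\phi_j-\varphi)\le\sup_X(\phi-\varphi)
$$
for $X$ compact and $\varphi$ continuous. In particular $\phi(z)\geq\limsup\phi_j(z_j)$ if $z_j\to z$.

\smallskip\noindent\textit{(A2) Two constants estimate.}
Let $\phi$ be psh in $\B_r$, with $\phi\le A$ in $\B_r$, $A\geq0$, and $\phi\le0$ in $B_r$. Then $\phi(z)\le CA|y|/r$ in $\B_{r/4}$. This is the harmonic measure estimate for $\zeta\mapsto\phi(x+\zeta y/|y|)$ in the upper half-disc of radius $r/2$. Applied to $\phi+m$ with $m\to\infty$, it shows that a psh function $\not\equiv-\infty$ on a connected set cannot equal $-\infty$ on a real ball.

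\smallskip\noindent\textit{(A3) Normalization of potentials.}
If $\phi$ is admissible in $\B_2$, there is a real holomorphic function $w$ in $\B_2$ such that
$$
\|\phi-\re w\|_{L^1(\B_1)}\le1+C\int_{\B_2}\Delta\phi.
$$
Indeed, by the $\partial\bar\partial$-lemma, $i\partial\bar\partial$ maps the Fr\'echet space of real $L^1_\loc$ functions whose complex Hessian is a measure onto the space of closed real $(1,1)$-currents of order zero. The open mapping theorem gives the bound for some holomorphic $w$. Averaging $w(z)$ with $\overline{w(\bar z)}$ makes it real.

\smallskip\noindent\textit{(A4) Holomorphic extension.}
A solution of $Q(\partial)V+cV=0$ in $\R^n$, with $c\geq0$, is entire. There are $\tau,C>0$, depending only on $Q$, such that for $x_0\in\R^n$ and $r>0$,
$$
\sup_{x_0+\B_{\tau r}}|V|\le Ce^{C\sqrt c\,r}\sup_{x_0+B_r}|V|.
$$
This follows from the Poisson formula, because $V(x)e^{\sqrt c\,t}$ is harmonic after a linear change of variables.

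\smallskip\noindent\textit{(A5) Nodal sets.}
For an eigenfunction $u$, the set $\{u=|\nabla u|=0\}$ has Hausdorff dimension at most $n-2$ \cite{HarSim89}, so it does not disconnect a connected open set $O$. Suppose that another eigenfunction $v$, of any of our operators, has the same zeros in $O$. Near a regular zero of $u$, both functions change sign across the same hypersurface, by the strong maximum principle. Hence $uv$ has one sign in $O$.

An eigenfunction with large eigenvalue $\mu$ vanishes somewhere in each ball of radius $C\mu^{-1/2}$ contained in $\Omega$, by domain monotonicity.

If $U_k\to U\not\equiv0$ as in Lemma \ref{lem:compact}, the doubling theorem of Garofalo and Lin \cite{GarLin87} gives, for each $R$, constants $C$ and $r_0$ such that
$$
\int_{x+B_{2r}}U_k^2\le C\int_{x+B_r}U_k^2\qquad\text{for }x\in B_R,\ r\le r_0,\ k\text{ large}.
$$

\smallskip\noindent\textit{(A6) Weyl laws.}
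For an eigenbasis of $H$ and $W\in C(M)$,
$$
(2\pi h)^n\#\{k:h^2\lambda_k\le1\}\to\vol\{p\le1\},\qquad\frac1m\sum_{k\le m}\int_\Omega Wu_k^2\to\frac1{\vol_g\Omega}\int_\Omega W.
$$
No boundary regularity is needed. The diagonal of the Dirichlet heat kernel is bounded by that of $M$, and is asymptotic to $(4\pi t)^{-n/2}$ at each point of $\Omega$. Dominated convergence and Karamata's theorem give both limits.

\smallskip\noindent\textit{(A7) Semiclassical calculus} \cite[Chapters 4, 5 and 14]{Zwo12}.
For $a\in C_c^\infty(T^*\Omega)$ we choose a quantization $\Op_h(a)$ whose kernel is supported in a fixed compact subset of $\Omega\times\Omega$. It is bounded on $L^2$ uniformly in $h$, and
$$
(2\pi h)^n\|\Op_h(a)\|_{HS}^2\to\int|a|^2,\qquad\frac ih[h^2H,\Op_h(a)]=\Op_h(\{p,a\})+O(h).
$$
If $\|u_k\|=1$ and $h_k\to0$, then along a subsequence $\langle\Op_{h_k}(a)u_k,u_k\rangle\to\int a\,d\nu$ for all $a$. The limit $\nu$ is a positive measure of mass at most one, called a semiclassical measure, and $\|\Op_{h_k}(a)u_k\|^2\to\int|a|^2d\nu$. Weighted sums of such states with bounded total weight have positive limits in the same way. If $Hu_k=\lambda_ku_k$ and $h_k^2\lambda_k\to E$, then $\nu$ is supported in $\{p=E\}$ and is invariant: $\int\{p,a\}\,d\nu=0$ for all $a$.

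\end{document}
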